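\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Mat}{\mathbb M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
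\newcommand{\fB}{\mathfrak B}
\newcommand{\sU}{\mathscr U}
\DeclareMathOperator{\Tr}{Tr}

\title[Coarseness and sharp absorption]{Coarseness and sharp absorption for von Neumann algebras of hyperbolically embedded subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be an infinite hyperbolically embedded subgroup of a countable group $G$, and let $\cQ\subset\cL(G)$ be an amenable von Neumann subalgebra. We show that the $\cL(H)$-$\cQ$-bimodule $\ell^2G$ is the direct sum of a coarse bimodule and a bimodule of $\cL(H)$-dimension at most one. Hence either a corner of $\cQ$ embeds into $\cL(H)$, or the two algebras form a coarse pair. The same holds if $\cQ$ has property Gamma or is amenable relative to $\cL(H)$, and there is a version for all tracial crossed products.

It follows that if one weakly null sequence of unitaries of $\cL(H)$ lies within $\varepsilon$ of $\cQ$, then the unit ball of $\cQ$ lies within $\sqrt2\,\varepsilon$ of $\cL(H)$. The constant $\sqrt2$ is optimal. The case $\varepsilon=0$ contains the amenable absorption theorem of Ariza Mej\'ia, Chifan, Fern\'andez Quero and Ioana.
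\end{abstract}

\maketitle

\section{Introduction}

By Connes' theorem \cite{Co76}, amenable tracial von Neumann algebras are hyperfinite, so their isomorphism types are known. Much less is known about how two of them can be placed inside a non-amenable algebra. The first decisive result is due to Popa \cite{Po83}, who proved that a free generator of $\mathbb F_n$ generates a maximal amenable subalgebra of $\cL(\mathbb F_n)$.

Popa's theorem has been extended in two directions. For free products, Houdayer \cite{Ho15} showed that a free factor absorbs every subalgebra with property Gamma that meets it diffusely. Further proofs and extensions were given in \cite{Oz15,BH18,HJNS21}. For groups with negative curvature, Boutonnet and Carderi \cite{BC17} showed that infinite maximal amenable subgroups of hyperbolic groups give maximal amenable subalgebras. In \cite{BC15} they found a short proof based on central states.

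Recently, Ariza Mej\'ia, Chifan, Fern\'andez Quero and Ioana \cite[Theorem A]{ACFI} proved amenable absorption for every infinite hyperbolically embedded subgroup $H<G$: if $\cQ\subset\cL(G)$ is amenable and $\cQ\cap\cL(H)$ is diffuse, then $\cQ\subset\cL(H)$. They proposed this as evidence that the Peterson--Thom conjecture \cite{PT11} extends from free groups to hyperbolic groups.

For free group factors, Hayes \cite{Ha18} and Popa \cite[Section 5]{Po21} predicted something stronger than the Peterson--Thom conjecture. Two subalgebras $\cN,\cQ\subset\cM$ form a \emph{coarse pair} if the $\cN$-$\cQ$-bimodule $L^2\cM$ embeds into a multiple of $L^2\cN\otimes L^2\cQ$. The prediction is that bimodules over maximal amenable subalgebras are coarse, apart from the pieces produced by unitary conjugacy. Hayes, Jekel and Kunnawalkam Elayavalli \cite{HJKE25} deduced this coarseness conjecture from the random matrix solution of the Peterson--Thom conjecture \cite{Ha22,BeC22,BoC23}. Their proof needs matrix models for the ambient algebra.

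\subsection{Main results}
We prove the predicted dichotomy in an arbitrary countable group, whenever one of the two algebras comes from a hyperbolically embedded subgroup. Nothing is assumed about the intersection of the two algebras, and the second one need not be amenable.

\begin{main}\label{A}
Let $H$ be an infinite hyperbolically embedded subgroup of a countable group $G$, and put $\cM=\cL(G)$ and $\cN=\cL(H)$. Let $\cQ\subset\cM$ be a von Neumann subalgebra satisfying one of the following conditions.
\begin{enumerate}
\item[(a)] $\cQ$ is amenable or, more generally, amenable relative to $\cN$.
\item[(b)] $\cQ'\cap\cM^\omega$ is diffuse or, more generally, $\cQ$ is inner amenable in $\cM$ (Definition \ref{inner}).
\end{enumerate}
Then $L^2\cM=\cH_0\oplus\cH_1$ as an $\cN$-$\cQ$-bimodule, where
\[
\dim_\cN\cH_0\le1\qquad\text{and}\qquad\cH_1\ \text{embeds into}\ (L^2\cN\otimes L^2\cQ)^{\oplus\infty}.
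\]
Moreover, there are a projection $z\in\cQ'\cap\cM$ and a partial isometry $v\in\Mat_{\infty,1}(\cM)$ such that
\[
(L^2\cM)z=\bigoplus_{gH\in G/H}u_g\cH_0,\qquad v^*v=z,\qquad v\cQ v^*\subset\Mat_\infty(\cN).
\]
\end{main}

Here are some pairs $H<G$ to which the theorem applies; see \cite{DGO}.
\begin{enumerate}
\item Maximal infinite virtually cyclic subgroups of hyperbolic groups.
\item Infinite peripheral subgroups of relatively hyperbolic groups.
\item The maximal virtually cyclic subgroup containing a pseudo-Anosov mapping class, or a fully irreducible element of $\mathrm{Out}(\mathbb F_n)$.
\end{enumerate}
No exactness or hyperlinearity is required of $G$. Besides factors with property Gamma, condition (b) covers all copies of von Neumann algebras of inner amenable groups, which need not have property Gamma \cite{Va12}. If $G$ is weakly amenable, it also covers all algebras with a diffuse amenable regular subalgebra (Proposition \ref{examples}).

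\begin{mcor}\label{B}
In the setting of Theorem \ref{A}, suppose that $\cQ$ is diffuse. The following are equivalent.
\begin{enumerate}
\item $\cQ\not\prec_\cM\cN$.
\item $\cN$ and $\cQ$ form a coarse pair.
\item $\|\E_\cN(xy_nx')\|_2\to0$ for all $x,x'\in\cM$ and every bounded weakly null sequence $y_n\in\cQ$.
\item $\cA\not\prec_\cM\cN$ for every diffuse von Neumann subalgebra $\cA\subset\cQ$.
\end{enumerate}
\end{mcor}

The dimension bound in Theorem \ref{A} gives a quantitative form of absorption, with the best possible constant.

\begin{main}\label{C}
In the setting of Theorem \ref{A}, every weakly null sequence of unitaries $a_n\in\cN$ satisfies
\begin{equation}\label{sharp}
\sup_{y\in(\cQ)_1}\|y-\E_\cN(y)\|_2\ \le\ \sqrt2\,\liminf_{n\to\infty}\|a_n-\E_\cQ(a_n)\|_2 .
\end{equation}
In particular, if $\cQ\cap\cN$ is diffuse, then $\cQ\subset\cN$. For every such pair $H\ne G$, the constant $\sqrt2$ is optimal, even among abelian subalgebras $\cQ$.
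\end{main}

For amenable $\cQ$, the second assertion is \cite[Theorem A]{ACFI}. Under condition (b), it carries the Gamma absorption of \cite{Ho15} and the Gamma maximality of \cite{BC17} over to all hyperbolically embedded subgroups. Theorem \ref{general} extends Theorem \ref{A} and \eqref{sharp} to crossed products.

In a hyperbolic group the dichotomy does not need malnormality, and all amenable subgroups can be treated at once.

\begin{main}\label{D}
Let $G$ be an infinite hyperbolic group and let $\cQ\subset\cM=\cL(G)$ be amenable.
\begin{enumerate}
\item If $H<G$ is infinite and quasiconvex, then the $\cL(H)$-$\cQ$-bimodule $L^2\cM$ is the direct sum of a coarse bimodule and a bimodule whose $\cL(H)$-dimension is bounded by a constant independent of $\cQ$. So either $\cQ\prec_\cM\cL(H)$, or $\cL(H)$ and $\cQ$ form a coarse pair.
\item Let $\mathcal E$ be a set of representatives of the conjugacy classes of maximal infinite virtually cyclic subgroups. There is a partition $1=z_0+\sum_{H\in\mathcal E}z_H$ into projections of $\cQ'\cap\cM$ such that, for each $H\in\mathcal E$, the algebra $\cQ z_H$ is conjugated into $\Mat_\infty(\cL(H))$ by a partial isometry with initial projection $z_H$, and the $\cL(H)$-$\cQ$-bimodule $(L^2\cM)(1-z_H)$ is coarse.
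\end{enumerate}
\end{main}

The proofs start from the central state method of \cite{BC15,Oz15}. That method uses a set $Z$, fixed by $H$, whose translates under $G/H$ are disjoint. We use in addition that $H$ acts \emph{properly} on the complement of $Z$. A $\cQ$-central state gives a $G$-covariant operator valued measure which commutes with the right action of $\cQ$. The part of this measure carried by $Z$ has dimension at most one. The rest is coarse, by the classical imprimitivity construction.

Under condition (b) there may be no central state. We then measure only those subsets of $\beta G\setminus G$ that are invariant under right translations. This idea comes from the work of Boutonnet, Ioana and Peterson on proper proximality \cite{BIP21}. The link between proper proximality and hyperbolically embedded subgroups is studied by Osin, Toyosawa and Yang \cite{OTY26}. By other methods, Chifan has recently obtained intertwining theorems for asymptotic commutants under a Fourier concentration hypothesis \cite{Ch26a}, and an asymptotic orthogonality theorem for commuting non-amenable subfactors \cite{Ch26b}.

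We do not prove the Peterson--Thom conjecture for hyperbolic groups, in which neither algebra is assumed to come from a subgroup. Section \ref{PT} explains which case follows from our results and which case is left.

\section{Preliminaries}

\subsection{Tracial von Neumann algebras}
Von Neumann subalgebras are unital, $(\cQ)_1$ is the unit ball of $\cQ$, and $\E_\cQ$ is the trace preserving conditional expectation onto $\cQ$. The following notation is fixed for the rest of the paper. The group $G$ is countable, $H<G$ is a subgroup, and $G\curvearrowright(\cB,\tau)$ is a trace preserving action on a separable tracial von Neumann algebra. We put
\[
\cM=\cB\rtimes G,\qquad\cN=\cB\rtimes H,
\]
and $\cQ\subset\cM$ is a von Neumann subalgebra. The introduction concerns the case $\cB=\C$.

We view $\cM$ as a subspace of $L^2\cM$, let it act by left multiplication, and write $\rho(x)\xi=\xi x$. The algebra $\ell^\infty(G)$ acts diagonally on $L^2\cM=\bigoplus_g(L^2\cB)u_g$. It commutes with $\cB$ and with $\rho(\cB)$. Conjugation by $u_g$ and by $\rho(u_g)$ implements left and right translation on it.

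Choose representatives $(g_i)_{i\in I}$ for the right cosets of $H$, with $1\in I\subset\mathbb N$ and $g_1=1$. The map
\[
U:(L^2\cN)^{\oplus I}\to L^2\cM,\qquad U((\xi_i)_i)=\sum_i\xi_iu_{g_i},
\]
is a left $\cN$-linear unitary. We think of its domain as a space of rows. Then $U$ identifies the commutant $\cN'\subset\fB(L^2\cM)$ with the right multiplications by $\Mat_I(\cN)=\fB(\ell^2I)\overline\otimes\cN$. The canonical semifinite trace on $\cN'$ is
\begin{equation}\label{trace}
\Tr(T)=\sum_{i\in I}\langle Tu_{g_i},u_{g_i}\rangle\qquad(T\ge0),
\end{equation}
and $\dim_\cN(eL^2\cM)=\Tr(e)$ for a projection $e\in\cN'$. The projection $e_\cN$ onto $L^2\cN$ corresponds to the matrix unit $e_{11}$, and $\Tr(Te_\cN)=\langle T1,1\rangle$ for all $T\in\cN'$.

By \cite[Theorem 2.1 and Corollary 2.3]{Po06}, $L^2\cM$ has a nonzero $\cN$-$\cQ$-subbimodule of finite $\cN$-dimension if and only if there is no sequence $y_n\in\sU(\cQ)$ with $\|\E_\cN(xy_nx')\|_2\to0$ for all $x,x'\in\cM$. In this case one writes $\cQ\prec_\cM\cN$.

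We call an $\cN$-$\cQ$-bimodule \emph{coarse over $\cB$} if it embeds into a multiple of
\[
L^2\cN\otimes_\cB L^2\cM=\bigoplus_{h\in H}u_h\otimes L^2\cM .
\]
For $\cB=\C$ this is equivalent to embedding into a multiple of $L^2\cN\otimes L^2\cQ$, and we just say \emph{coarse}.

\begin{lem}\label{mixing}
Let $\cK$ be an $\cN$-$\cQ$-bimodule which is coarse over $\cB$. Let $a_n\in\cN$ and $y_n\in\cQ$ be bounded sequences, and let $\xi,\eta\in\cK$.
\begin{enumerate}
\item If $\|\E_\cB(a_nu_h^*)\|_2\to0$ for all $h\in H$, then $\langle a_n\xi y_n,\eta\rangle\to0$.
\item If $\cB=\C$ and $y_n\to0$ weakly, then $\langle a_n\xi y_n,\eta\rangle\to0$.
\item If $\cB=\C$, $\cQ$ is diffuse and $\dim_\cN\cK<\infty$, then $\cK=0$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1) and (2), by linearity and density we may take $\xi=u_h\otimes\zeta$ and $\eta=u_k\otimes\zeta'$. Then
\[
\langle a_n\xi y_n,\eta\rangle=\langle\E_\cB(u_k^*a_nu_h)\zeta,\zeta'y_n^*\rangle .
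\]
In case (1), $\E_\cB(u_k^*a_nu_h)\to0$ strongly. In case (2), this is a bounded sequence of scalars and $\zeta'y_n^*\to0$ weakly.

For (3), write $\cK=(L^2\cN)^{\oplus\infty}q$, where $q\in\Mat_\infty(\cN)$ is a projection of finite trace. Then $\cQ$ acts through a unital homomorphism $\theta:\cQ\to q\Mat_\infty(\cN)q$. Take weakly null unitaries $y_n\in\cQ$. Apply (2) to the $i$-th and $j$-th rows of $q$, with $a_n=(\theta(y_n)_{ij})^*$. This gives $\|\theta(y_n)_{ij}\|_2\to0$. The $i$-th row and the $i$-th column of $\theta(y_n)$ both have squared $2$-norm $\tau(q_{ii})$. So for every $m$,
\[
\sum_i\tau(q_{ii})=\sum_{i,j}\|\theta(y_n)_{ij}\|_2^2\le\sum_{i,j\le m}\|\theta(y_n)_{ij}\|_2^2+2\sum_{i>m}\tau(q_{ii}).
\]
Letting $n\to\infty$ and then $m\to\infty$ gives $q=0$.
\end{proof}

Following \cite{OP10}, $\cQ$ is \emph{amenable relative to $\cN$} if there is a $\cQ$-central state on $\langle\cM,e_\cN\rangle=\rho(\cN)'$ whose restriction to $\cM$ is $\tau$. If $\cQ$ is amenable, such a state exists on all of $\fB(L^2\cM)$. Our second hypothesis is the following.

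\begin{defn}\label{inner}
We say that $\cQ$ is \emph{inner amenable in $\cM$} (over $\cB$) if there are a subgroup $\mathcal G\subset\sU(\cQ)$ generating $\cQ$ and a state $\varphi$ on $\fB(L^2\cM)$ such that
\begin{enumerate}
\item[(i)] $\varphi(x)=\varphi(\rho(x))=\tau(x)$ for all $x\in\cM$;
\item[(ii)] $\varphi(1_{\{g\}})=0$ for all $g\in G$;
\item[(iii)] $\varphi$ is invariant under conjugation by $u\rho(u)^*$ for all $u\in\mathcal G$.
\end{enumerate}
\end{defn}

\begin{prop}\label{examples}
Let $\cB=\C$. Each of the following implies that $\cQ$ is inner amenable in $\cM$.
\begin{enumerate}
\item $\cQ'\cap\cM^\omega$ is diffuse, for a free ultrafilter $\omega$ on $\mathbb N$.
\item $\cQ\cong\cL(\Lambda)$, where the group $\Lambda$ has a conjugation invariant mean vanishing on finite sets.
\item $G$ is weakly amenable and $\cQ$ has a diffuse amenable regular subalgebra $\cA$.
\end{enumerate}
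\end{prop}

\begin{proof}
(1) Take a Haar unitary in $\cQ'\cap\cM^\omega$. Its powers tend weakly to $0$. Lifting them to sequences of unitaries and diagonalizing, we find weakly null unitaries $w_n\in\cM$ with $\|[w_n,y]\|_2\to0$ for all $y\in\cQ$. Any weak$^*$ cluster point of the states $T\mapsto\langle Tw_n,w_n\rangle$ satisfies (i)--(iii), with $\mathcal G=\sU(\cQ)$.

(2) Let $\mathcal G=\{w_s:s\in\Lambda\}$ be the canonical unitaries and let $m$ be the mean. Put $\varphi(T)=\int\langle Tw_s,w_s\rangle\,dm(s)$. Conditions (i) and (iii) are clear. Condition (ii) holds because $w_s\to0$ weakly as $s\to\infty$.

(3) Let $\mathcal G$ be the normalizer of $\cA$ in $\cQ$. By \cite[Theorem B]{Oz12}, its action on $\cA$ is weakly compact. By \cite[Section 3]{OP10}, this means that there is a net of unit vectors $\eta_n\in L^2(\cA\overline\otimes\overline\cA)_+$ such that
\[
\langle(a\otimes1)\eta_n,\eta_n\rangle=\tau(a),\qquad\|(w\otimes\overline w)\eta_n-\eta_n\|_2\to0,\qquad\|[u\otimes\overline u,\eta_n]\|_2\to0
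\]
for $a\in\cA$, $w\in\sU(\cA)$ and $u\in\mathcal G$. Let $\varphi$ be a cluster point of the states $T\mapsto\langle(T\otimes1)\eta_n,\eta_n\rangle$. The first relation and $\eta_n=\eta_n^*$ give (i), and the third gives (iii). The second shows that $\varphi$ is $\cA$-central. For a Haar unitary $w\in\cA$, the rank one projections $w^j1_{\{g\}}w^{-j}$, $j\in\Z$, are mutually orthogonal. This gives (ii).
\end{proof}

\subsection{Acylindrically hyperbolic groups}
Let $X\subset G$ be a set which generates $G$ together with $H$. Let $\Gamma$ be the Cayley graph of $G$ with respect to $X\sqcup H$, with graph metric $d$. Let $\Gamma_H$ be the subgraph with vertex set $H$ and edges labelled by $H$. For $h,h'\in H$, let $\widehat d(h,h')\in[0,\infty]$ be the least length of a path in $\Gamma$ from $h$ to $h'$ which uses no edge of $\Gamma_H$.

The subgroup $H$ is \emph{hyperbolically embedded} \cite{DGO} if, for some $X$, the graph $\Gamma$ is hyperbolic and all $\widehat d$-balls of finite radius are finite. The groups with a proper infinite hyperbolically embedded subgroup are exactly the acylindrically hyperbolic ones \cite{Os16}. We need one result about this notion, a special case of the bound on isolated components.

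\begin{thm}[{\cite[Proposition 4.14]{DGO}}]\label{polygon}
Let $H$ be hyperbolically embedded in $G$. There is $C>0$ with the following property. If one side of a geodesic $n$-gon in $\Gamma$ is an edge of $\Gamma_H$ from $h$ to $h'$, and no other side contains an edge of $\Gamma_H$, then $\widehat d(h,h')\le Cn$.
\end{thm}

The next lemma collects standard properties of nearest point projections; compare \cite[Section 4]{DGO}. Part (3) is a form of Behrstock's inequality.

\begin{lem}\label{projection}
Let $H$ be hyperbolically embedded in $G$. There are a map $\pi:G\to H$, with $\pi(hg)=h\pi(g)$ for $h\in H$ and $g\in G$, and a finite symmetric set $D\subset H$ containing $1$, such that the following hold.
\begin{enumerate}
\item If $g\notin H$, then $\pi(gH)\subset\pi(g)D$.
\item For $h\in H$ and $k\in G$, we have $\pi(gk)\in hD$ for all but finitely many $g\in\pi^{-1}(h)$.
\item Let $g\notin H$ and put $F_g=\pi(g)D^2\cup\pi(g^{-1})D^2$. Then every $x\in G$ satisfies $\pi(x)\in F_g$ or $\pi(g^{-1}x)\in F_g$.
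\end{enumerate}
\end{lem}

\begin{proof}
For one element $g$ of each right coset of $H$, choose a point $\pi(g)\in H$ nearest to $g$, and extend equivariantly. Put $D=\{h\in H:\widehat d(1,h)\le4C\}$. We claim that
\begin{equation}\label{bgi}
\pi(g')\in\pi(g)D\quad\text{whenever some geodesic from $g$ to $g'$ has no vertex in $H$.}
\end{equation}
Indeed, a geodesic from $g$ to $\pi(g)$ has only one vertex in $H$, so it contains no edge of $\Gamma_H$. The same holds for $g'$. If $\pi(g)\ne\pi(g')$, these three geodesics and the edge of $\Gamma_H$ from $\pi(g)$ to $\pi(g')$ form a quadrilateral to which Theorem \ref{polygon} applies.

(1) Distinct points of $gH$ are joined by an edge, and its endpoints are not in $H$. Apply \eqref{bgi}.

(2) Let $S$ be the vertex set of a geodesic from $1$ to $k$. By \eqref{bgi}, $\pi(gk)\in\pi(g)D$ unless $g\in HS^{-1}$. By equivariance, $\pi^{-1}(h)$ meets each right coset of $H$ in exactly one point. So $\pi^{-1}(h)\cap HS^{-1}$ is finite.

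(3) Suppose that $d(x,gH)\le d(x,H)$, and take a shortest path from $x$ to $gH$. Its last vertex lies in $gH$, and the others are at distance less than $d(x,H)$ from $x$. So it has no vertex in $H$. By \eqref{bgi} and (1), $\pi(x)\in\pi(gH)D\subset\pi(g)D^2$. If $d(x,H)\le d(x,gH)$, apply the same argument to $g^{-1}x$ and $g^{-1}$.
\end{proof}

\section{Limit sets of subgroups}

A \emph{measurable $G$-space} is a $G$-set $\Omega$ with a $G$-invariant $\sigma$-algebra. The $\sigma$-algebra need not separate points. A measurable set $E$ is \emph{$H$-wandering} if $hE\cap E\ne\varnothing$ for only finitely many $h\in H$. Translates of such a set by elements of $H$ are again $H$-wandering.

\begin{defn}
An $H$-invariant measurable set $Z\subset\Omega$ is a \emph{limit set for $H$ of multiplicity at most $n$} if
\begin{enumerate}
\item[(L1)] $\Omega\setminus Z$ is a countable union of $H$-wandering sets, and
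\item[(L2)] $\sum_{gH\in G/H}1_{gZ}\le n$.
\end{enumerate}
\end{defn}

We construct limit sets in three spaces. They will be used for the two cases of Theorem \ref{A} and for Theorem \ref{D}. Compact spaces carry their Baire $\sigma$-algebra, that is, the one generated by the continuous functions.

\begin{prop}\label{cosets}
If $H$ is hyperbolically embedded in $G$, then the Stone--\v Cech compactification $\Omega=\beta(G/H)$ contains a limit set for $H$ of multiplicity at most one.
\end{prop}

\begin{proof}
For $h\in H$ put $S_h=\{xH\ne H:h\in\pi(xH)\}$, so that $S_h=hS_1$. By Lemma \ref{projection}(1), $S_h\cap S_1=\varnothing$ unless $h\in D$. Disjoint subsets of $G/H$ have disjoint clopen closures in $\Omega$. So the closure $E$ of $S_1$ is $H$-wandering, and $Z=\Omega\setminus HE$ satisfies (L1).

Let $g\notin H$. We claim that $G/H=F_gS_1\cup gF_gS_1$. A coset other than $H$ and $gH$ lies in this union by Lemma \ref{projection}(3). For the remaining two, we have $gH\in S_{\pi(g)}$ and $H\in gS_{\pi(g^{-1})}$. As $F_g$ is finite, taking closures gives $\Omega=F_gE\cup gF_gE$. Hence $Z\cap gZ=\varnothing$.
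\end{proof}

\begin{prop}\label{corona}
Let $\Omega=\beta G\setminus G$, with $G$ acting by left translations. Give $\Omega$ the $\sigma$-algebra of those Baire subsets of $\beta G$ which lie in $\Omega$ and are invariant under all right translations. If $H$ is hyperbolically embedded in $G$, then $\Omega$ contains a limit set for $H$ of multiplicity at most one.
\end{prop}

\begin{proof}
Since $G$ is countable, $\Omega$ is a Baire set. View its points as free ultrafilters on $G$, and let $C_h\subset\Omega$ consist of those containing $\pi^{-1}(h)$. These are disjoint Baire sets with $C_h=hC_1$. By Lemma \ref{projection}(2), $C_1k\subset DC_1$ for every $k\in G$. So the right invariant Baire set $E=\bigcup_{k\in G}C_1k$ satisfies
\[
C_1\subset E\subset DC_1 .
\]
Here it is essential that $D$ does not depend on $k$. The second inclusion shows that $hE\cap E=\varnothing$ unless $h\in D^2$. Thus $Z=\Omega\setminus HE$ satisfies (L1). For $g\notin H$, Lemma \ref{projection}(3) gives $\Omega=F_gC_1\cup gF_gC_1$. By the first inclusion, $Z\cap gZ=\varnothing$.
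\end{proof}

\begin{prop}\label{gromov}
Let $G$ be hyperbolic and let $H<G$ be infinite and quasiconvex. Then the set $\Lambda H$ of accumulation points of $H$ in the Gromov boundary $\partial G$ is a limit set for $H$ of finite multiplicity.
\end{prop}

\begin{proof}
The action of $G$ on $\partial G$ is a convergence action. So $H$ acts properly discontinuously on $\partial G\setminus\Lambda H$ \cite{Bo99}, that is, compact subsets of this open set are $H$-wandering. The set is $\sigma$-compact, which gives (L1).

By quasiconvexity, there is $R$ such that every geodesic ray converging to a point of $\Lambda H$ eventually stays within distance $R$ of $H$. Suppose that a point of $\partial G$ lies in $k_1\Lambda H,\dots,k_m\Lambda H$, where the cosets $k_jH$ are distinct. A sufficiently distant vertex on a ray to this point is within distance $R$ of all these cosets. So $m$ is at most the cardinality of a ball of radius $R$ in $G$.
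\end{proof}

\section{Covariant measures and the bimodule decomposition}

\begin{defn}
Let $\Omega$ be a measurable $G$-space. A \emph{$\cQ$-invariant covariant measure} on $\Omega$ is a unital positive linear map $\Psi$ from the bounded measurable functions on $\Omega$ to $\fB(L^2\cM)$ such that
\begin{enumerate}
\item[(M1)] $\Psi(f_n)\to\Psi(f)$ strongly whenever $(f_n)$ is bounded and $f_n\to f$ pointwise;
\item[(M2)] $\Psi(g\cdot f)=u_g\Psi(f)u_g^*$ for all $g\in G$, where $g\cdot f=f(g^{-1}\,\cdot)$;
\item[(M3)] the range of $\Psi$ commutes with $\cB$ and with $\rho(\cQ)$.
\end{enumerate}
\end{defn}

\begin{prop}\label{measure}
A $\cQ$-invariant covariant measure exists in each of the following cases.
\begin{enumerate}
\item $\cQ$ is amenable relative to $\cN$, and $\Omega=\beta(G/H)$.
\item $\cQ$ is amenable, and $\Omega$ is any nonempty compact $G$-space.
\item $\cQ$ is inner amenable in $\cM$, and $\Omega$ is the measurable space of Proposition \ref{corona}.
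\end{enumerate}
\end{prop}

\begin{proof}
In each case we have a C$^*$-algebra $\mathcal C\supset\cM$, a state $\varphi$ on $\mathcal C$ extending $\tau$, a compact $G$-space $K$, and a unital equivariant homomorphism $C(K)\to\ell^\infty(G)\cap\mathcal C$.
\begin{itemize}
\item In case (1), $\mathcal C=\langle\cM,e_\cN\rangle$, the state is $\cQ$-central, $K=\Omega$, and $C(K)=\ell^\infty(G/H)$.
\item In case (2), $\mathcal C=\fB(L^2\cM)$, the state is $\cQ$-central, $K=\Omega$, and we compose functions with an orbit map $G\to K$.
\item In case (3), $\mathcal C=\fB(L^2\cM)$, the state is that of Definition \ref{inner}, and $K=\beta G$.
\end{itemize}
Let $(\kappa,\cK,\xi)$ be the GNS triple of $\varphi$. By the spectral theorem, the representation of $C(K)$ on $\cK$ extends uniquely to bounded Baire functions so that bounded pointwise convergent sequences become strongly convergent. The extension, still denoted by $\kappa$, takes values in $\kappa(\mathcal C)''$. It inherits the covariance and commutation relations of $C(K)$.

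The formula $Vx=\kappa(x)\xi$ defines a left $\cM$-linear isometry $V:L^2\cM\to\cK$. Put $\Psi(f)=V^*\kappa(f)V$. This is a unital positive map on the bounded Baire functions on $K$. It satisfies (M1) and (M2), and its range commutes with $\cB$. For $x,y\in\cM$, write $T=\kappa(y)^*\kappa(f)\kappa(x)\in\kappa(\mathcal C)''$. Given $u\in\sU(\cQ)$, the operator $\Psi(f)$ commutes with $\rho(u)$ if and only if
\begin{equation}\label{central}
\langle T\kappa(u)\xi,\kappa(u)\xi\rangle=\langle T\xi,\xi\rangle\qquad\text{for all }x,y\in\cM.
\end{equation}
In cases (1) and (2), the vectors $\xi$ and $\kappa(u)\xi$ define the same state on $\kappa(\mathcal C)$, hence on $\kappa(\mathcal C)''$. So \eqref{central} holds, and these cases are complete.

In case (3), we extend functions on $\Omega$ by zero to $\beta G$. For $b\in\cB$ and $g,k\in G$, condition (ii) gives
\[
\kappa(1_{\{g\}})\kappa(bu_k)\xi=\kappa(bu_k)\kappa(1_{\{k^{-1}g\}})\xi=0 .
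\]
Thus $\Psi(1_{\{g\}})=0$ for all $g$, and so $\Psi(1_\Omega)=1$.

It remains to prove \eqref{central} for right invariant $f$ and $u\in\mathcal G$. Let $\cM_0$ be the $*$-algebra generated by $\cB$ and the unitaries $u_g$, and write $r(m)=\kappa(\rho(m))$ for $m\in\cM$. By right invariance, $\kappa(f)$ commutes with $r(\cM_0)$. Hence so does $S=\kappa(u)^*T\kappa(u)$. Choose contractions $m_n\in\cM_0$ with $\|m_n-u\|_2\to0$. By (i), $\|r(m)\xi\|=\|m\|_2$ for all $m\in\cM$. Therefore
\[
\langle Sr(u)^*\xi,r(u)^*\xi\rangle=\lim_n\langle Sr(m_n)^*\xi,r(m_n)^*\xi\rangle=\lim_n\langle Sr(m_n^*m_n)\xi,\xi\rangle=\langle S\xi,\xi\rangle .
\]
The right side is $\langle T\kappa(u)\xi,\kappa(u)\xi\rangle$. The left side is $\langle T\eta,\eta\rangle$ with $\eta=\kappa(u\rho(u)^*)\xi$, which equals $\langle T\xi,\xi\rangle$ by (iii). This proves \eqref{central}. Since $\mathcal G$ generates $\cQ$, condition (M3) follows.
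\end{proof}

\begin{thm}\label{decomposition}
Let $\Psi$ be a $\cQ$-invariant covariant measure on $\Omega$, and let $Z\subset\Omega$ be a limit set for $H$ of multiplicity at most $n$. Let $e$ be the projection onto $\cH_0=\ker(1-\Psi(1_Z))$, and put $\cH_1=\cH_0^\perp$.
\begin{enumerate}
\item $\cH_0$ and $\cH_1$ are $\cN$-$\cQ$-bimodules, $\dim_\cN\cH_0\le n$, and $\cH_1$ is coarse over $\cB$.
\item Suppose that $n=1$. Then $\sum_{gH\in G/H}u_geu_g^*=\rho(z)$ for a projection $z\in\cQ'\cap\cM$ with $\tau(z)=\Tr(e)$. Let $q\in\Mat_I(\cN)$ be the projection corresponding to $e$. There is a column $v=(v_i)_i\in\Mat_{I,1}(\cM)$ such that
\[
v^*v=z,\qquad vv^*=q,\qquad v\cQ v^*\subset\Mat_I(\cN),\qquad v_1=e(1).
\]
\end{enumerate}
\end{thm}

\begin{proof}
(1) Put $b=\Psi(1_Z)$. Since $Z$ is $H$-invariant, $b$ commutes with $\cN$ and with $\rho(\cQ)$. So does $e$, and $e\le b$. By (L2),
\begin{equation}\label{translates}
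\sum_{gH\in G/H}u_geu_g^*\le\sum_{gH\in G/H}\Psi(1_{gZ})\le n .
\end{equation}
The elements $g_i^{-1}$ represent $G/H$. Evaluating \eqref{translates} at the vector $1$ and using \eqref{trace}, we get $\Tr(e)\le n$.

Next write $\Omega\setminus Z=\bigcup_{j\ge1}E_j$ as in (L1), and choose integers $m_j\ge1$ with $\sum_{h\in H}1_{hE_j}\le m_j$. Put $f_0=\sum_j2^{-j}m_j^{-1}1_{E_j}$. The $H$-invariant function $F=\sum_{h\in H}h\cdot f_0$ vanishes on $Z$ and takes values in $(0,1]$ elsewhere. Let $f=f_0/F$ on $\Omega\setminus Z$ and $f=0$ on $Z$. Then $0\le f\le1$ and $\sum_hh\cdot f=1-1_Z$. So the positive operator $a=\Psi(f)$ satisfies
\[
\sum_{h\in H}u_hau_h^*=1-b .
\]
Define
\[
\Theta:L^2\cM\to L^2\cN\otimes_\cB L^2\cM,\qquad\Theta\zeta=\sum_{h\in H}u_h\otimes a^{1/2}u_h^*\zeta .
\]
Then $\Theta^*\Theta=1-b$, so $\Theta$ is bounded and its kernel is $\cH_0$. A change of summation index gives $\Theta u_k=u_k\Theta$ for $k\in H$. Since $a$ commutes with $\cB$ and $\rho(\cQ)$, the map $\Theta$ is left $\cB$-linear and right $\cQ$-linear. Thus $\Theta$ is $\cN$-$\cQ$-bimodular, and its polar part embeds $\cH_1$ into $L^2\cN\otimes_\cB L^2\cM$.

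(2) By \eqref{translates}, the projections $u_geu_g^*$, $gH\in G/H$, are mutually orthogonal. Their sum commutes with $\cM$ and with $\rho(\cQ)$. So it equals $\rho(z)$ for a projection $z\in\cQ'\cap\cM$, and \eqref{trace} gives $\tau(z)=\Tr(e)$.

Put $\cK_0=(L^2\cN)^{\oplus I}q$, so that $U\cK_0=\cH_0$. We have two orthogonal decompositions
\[
(L^2\cM)^{\oplus I}q=\bigoplus_{gH\in G/H}u_g\cK_0,\qquad(L^2\cM)z=\bigoplus_{gH\in G/H}u_g\cH_0 .
\]
Hence $W(u_g\zeta)=u_gU\zeta$, for $\zeta\in\cK_0$, defines a left $\cM$-linear unitary between these spaces. Such a map is right multiplication by a column $v$ over $\cM$ with $vv^*=q$ and $v^*v=z$.

The right action of $\cQ$ on $\cH_0$ has the form $(U\zeta)y=U(\zeta\theta(y))$ for a homomorphism $\theta:\cQ\to q\Mat_I(\cN)q$. Then $W(\zeta\theta(y))=(W\zeta)y$ on the whole domain of $W$. This says that $\theta(y)v=vy$, so $vyv^*=\theta(y)$. Finally, let $\delta_1$ be the row $(1,0,0,\dots)$. Then $e(1)=U(\delta_1q)=\delta_1qv=v_1$.
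\end{proof}

\section{Proofs of the main theorems and applications}

We first prove the crossed product form of Theorem \ref{A} and of inequality \eqref{sharp}.

\begin{thm}\label{general}
Let $H$ be hyperbolically embedded in $G$, and put $\cM=\cB\rtimes G$ and $\cN=\cB\rtimes H$. Let $\cQ\subset\cM$ be amenable relative to $\cN$, or inner amenable in $\cM$ over $\cB$.
\begin{enumerate}
\item There is a decomposition $L^2\cM=\cH_0\oplus\cH_1$ with all the properties listed in Theorem \ref{decomposition} for $n=1$.
\item Inequality \eqref{sharp} holds for every sequence $a_n\in\sU(\cN)$ such that $\|\E_\cB(a_nu_h^*)\|_2\to0$ for all $h\in H$.
\item If $\cQ\cap\cN\not\prec_\cN\cB$, then $\cQ\subset\cN$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Apply Theorem \ref{decomposition}. In the first case use Propositions \ref{cosets} and \ref{measure}(1). In the second use Propositions \ref{corona} and \ref{measure}(3).

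(2) Put $p=e_\cN$ and
\[
\alpha=\Tr(ep),\qquad\beta=\Tr(epep).
\]
Since $p$ corresponds to $e_{11}$ and $q_{11}=v_1v_1^*$, we have $\beta=\tau(q_{11}^2)=\|v_1\|_4^4$. We compare both sides of \eqref{sharp} with $1-\beta$.

\smallskip
\emph{The right side.} Let $y_n=\E_\cQ(a_n)$. Decompose the vector $1$ as $v_1+\zeta$, with $v_1\in\cH_0$ and $\zeta\in\cH_1$. These are orthogonal bimodules, so
\[
\|y_n\|_2^2=\langle a_n,y_n\rangle=\langle a_nv_1,v_1y_n\rangle+\langle a_n\zeta,\zeta y_n\rangle .
\]
The last term tends to $0$ by Lemma \ref{mixing}(1). By H\"older's inequality,
\[
|\langle a_nv_1,v_1y_n\rangle|=|\tau(y_n^*v_1^*a_nv_1)|\le\|y_n\|_2\,\|v_1\|_4^2=\|y_n\|_2\,\beta^{1/2}.
\]
Hence $\limsup_n\|y_n\|_2^2\le\beta$, that is,
\begin{equation}\label{right}
\liminf_n\|a_n-\E_\cQ(a_n)\|_2^2\ge1-\beta .
\end{equation}

\smallskip
\emph{The left side.} Let $y\in\sU(\cQ)$. For $T\in\cN'$ write $\widetilde T=\rho(y)^*T\rho(y)$. This operation preserves $\Tr$ and fixes $e$. Consider the blocks
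\[
p_0=epe,\qquad c=ep(1-e),\qquad p_1=(1-e)p(1-e).
\]
Then
\[
\|\E_\cN(y)\|_2^2=\Tr(\widetilde pp)=\Tr(\widetilde p_0p_0)+\Tr(\widetilde p_1p_1)+2\operatorname{Re}\Tr(\widetilde cc^*).
\]
We estimate the three terms. The operators $e-p_0$ and $e-\widetilde p_0$ are positive, so their product has nonnegative trace. This gives
\[
\Tr(\widetilde p_0p_0)\ge2\alpha-\Tr(e)\ge2\alpha-1 .
\]
The second term is nonnegative. For the third, $|\Tr(\widetilde cc^*)|\le\Tr(cc^*)=\alpha-\beta$. Adding up, $\|\E_\cN(y)\|_2^2\ge2\beta-1$, that is,
\begin{equation}\label{left}
\|y-\E_\cN(y)\|_2^2\le2(1-\beta).
\end{equation}
The unit ball of $\cQ$ is the closed convex hull of $\sU(\cQ)$, so \eqref{left} holds on $(\cQ)_1$. Together with \eqref{right}, this proves \eqref{sharp}.

(3) By Popa's criterion, a sequence as in (2) can be found in $\sU(\cQ\cap\cN)$. For this sequence the right side of \eqref{sharp} is zero.
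\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Take $\cB=\C$ in Theorem \ref{general}(1), and use Proposition \ref{examples}(1) for the first form of condition (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
If (1) holds, then $\cH_0=0$, which gives (2). Assume (2), and put $a_n=\E_\cN(xy_nx')$. Then $\|a_n\|_2^2=\langle a_n^*xy_n,(x')^*\rangle\to0$ by Lemma \ref{mixing}(2), which gives (3). A diffuse algebra contains weakly null unitaries, so (3) implies (4) by Popa's criterion. Clearly (4) implies (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
The first two assertions are the case $\cB=\C$ of Theorem \ref{general}(2) and (3). It remains to prove optimality.

Let $g\notin H$. If $h\in H\cap gHg^{-1}$, then $h\pi(g)=\pi(hg)\in\pi(g)D$ by Lemma \ref{projection}(1). So $H\cap gHg^{-1}$ is finite. Hence $H\times H$ acts on $G\setminus H$ with finite stabilizers, and $L^2\cM\ominus L^2\cN$ is a coarse $\cN$-$\cN$-bimodule.

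As $H$ is infinite, $\cN$ is diffuse. Fix a diffuse abelian subalgebra $\cA\subset\cN$ and weakly null unitaries $a_n\in\cA$. By Lemma \ref{mixing}(1),
\begin{equation}\label{commutator}
\|[k,a_n]\|_2\to\sqrt2\,\|k\|_2\qquad\text{for all }k\in\cM\text{ with }\E_\cN(k)=0 .
\end{equation}
In particular, for $g\notin H$ the element $k_0=u_g+u_g^*$ does not commute with $\cA$. So it fails to commute with some self-adjoint unitary $s\in\cA$. The element $k=k_0-sk_0s$ is nonzero and self-adjoint, and it satisfies $\E_\cN(k)=0$ and $sks=-k$.

For $t>0$ put $w=\exp(itk)$ and $\cQ_t=w^*\cA w$. The unitary $y=w^*sw=s\exp(2itk)$ lies in $\cQ_t$, and
\[
\|y-\E_\cN(y)\|_2=2t\|k\|_2+O(t^2).
\]
On the other hand, \eqref{commutator} gives
\[
\limsup_n\|a_n-\E_{\cQ_t}(a_n)\|_2\le\limsup_n\|a_n-w^*a_nw\|_2\le\sqrt2\,t\|k\|_2+O(t^2).
\]
Letting $t\to0$ shows that $\sqrt2$ cannot be replaced by a smaller constant.
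\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
By Proposition \ref{measure}(2), there is a $\cQ$-invariant covariant measure $\Psi$ on $\partial G$. Part (1) follows from Proposition \ref{gromov} and Theorem \ref{decomposition}(1).

For (2), recall that a maximal infinite virtually cyclic subgroup $H$ is quasiconvex and is the stabilizer of the two-point set $\Lambda H$. Moreover, distinct such subgroups have disjoint limit sets. So the sets $g\Lambda H$, for $H\in\mathcal E$ and $gH\in G/H$, are pairwise disjoint. Apply Theorem \ref{decomposition}(2) to each $H\in\mathcal E$, with the same $\Psi$. We obtain projections $e_H$ and $z_H$ and the required partial isometries, and
\[
\sum_{H\in\mathcal E}\rho(z_H)\le\sum_{H\in\mathcal E}\ \sum_{gH\in G/H}\Psi(1_{g\Lambda H})\le1 .
\]
Thus the $z_H$ are mutually orthogonal, and we put $z_0=1-\sum_Hz_H$. Since $e_H\le\rho(z_H)$, the bimodule $(L^2\cM)(1-z_H)$ lies in the coarse bimodule $(1-e_H)L^2\cM$.
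\end{proof}

\begin{rmk}
For general groups, malnormality of $H$ is not enough in Theorems \ref{A} and \ref{C}. The subgroup $H=\Z$ of the lamplighter group $G=(\Z/2\Z)\wr\Z$ is malnormal. The algebra $\cQ=\cL(G)$ is amenable and contains $\cL(H)$ properly.
\end{rmk}

\subsection{The Peterson--Thom conjecture}\label{PT}
It is conjectured in \cite[Section 5.1]{ACFI} that, for hyperbolic $G$, two amenable subalgebras of $\cL(G)$ with diffuse intersection generate an amenable subalgebra. Equivalently, every diffuse amenable subalgebra has a unique maximal amenable extension. Theorem \ref{D} gives this conclusion under a condition on bimodules alone.

\begin{cor}\label{unique}
Let $G$ be hyperbolic and let $\cA\subset\cM=\cL(G)$ be diffuse and amenable. Suppose that there is no nonzero projection $z\in\cA'\cap\cM$ such that $(L^2\cM)z$ is a coarse $\cL(H)$-$\cA$-bimodule for every $H\in\mathcal E$. Then $\cA$ is contained in a unique maximal amenable subalgebra of $\cM$.
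\end{cor}

\begin{proof}
Let $e_H$ and $z_H$ be the projections constructed for $\cA$ in the proof of Theorem \ref{D}. The hypothesis forces $z_0=0$, so $\sum_H\dim_{\cL(H)}(e_HL^2\cM)=\sum_H\tau(z_H)=1$. Define
\[
\cP=\{y\in\cM:\rho(y)e_H=e_H\rho(y)\text{ for all }H\in\mathcal E\}.
\]
This is a von Neumann algebra containing $\cA$. Its right action on $\bigoplus_He_HL^2\cM$ is faithful, because the left translates of these spaces span $L^2\cM$. So $\cP$ embeds normally into a direct sum of finite amplifications of the amenable algebras $\cL(H)$. Thus $\cP$ is amenable.

Now let $\cQ\supset\cA$ be amenable, with corresponding projections $e_H'$. The space $(1-e_H')L^2\cM$ is also coarse as an $\cL(H)$-$\cA$-bimodule. If $(1-e_H')e_H\ne0$, the polar part of this operator embeds a nonzero subbimodule of $e_HL^2\cM$ into it. This contradicts Lemma \ref{mixing}(3). Hence $e_H\le e_H'$ for all $H$. The dimensions of the spaces $e_H'L^2\cM$ add up to at most $1$, so $e_H'=e_H$ for all $H$. Therefore $\cQ\subset\cP$.
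\end{proof}

Our results leave the conjecture open when $z_0\ne0$, that is, when a piece of $\cA$ is coarse with respect to every infinite amenable subgroup of $G$. The proofs above use a limit set attached to a subgroup, and we have no substitute for it when both algebras are arbitrary.

\end{document}
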